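\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\CM}{\operatorname{CM}}
\newcommand{\sCM}{\underline{\operatorname{CM}}}
\newcommand{\MF}{\operatorname{MF}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\add}{\operatorname{add}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Cok}{\operatorname{Cok}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\cHom}{\mathcal{H}om}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\me}{\widetilde{\alpha}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
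\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Cluster tilting in arbitrary dimension]{Cluster tilting for hypersurface singularities of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Burban, Iyama, Keller and Reiten determined the plane curve singularities whose stable category of Cohen-Macaulay modules has a cluster tilting object. We take up this question in all dimensions. If a complex isolated hypersurface singularity of dimension $d$ has such an object, then its minimal exponent exceeds $(d-1)/2$ and its corank is at most five. Both bounds are optimal. In particular, we construct cluster tilting objects for singularities of corank five, which cannot be reached from curves or threefolds by Kn\"orrer periodicity. The obstruction also applies to non-commutative resolutions. It shows that complex singularities of finite Cohen-Macaulay type and dimension at least two are rational.
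\end{abstract}

\maketitle

\section*{Introduction}

Cluster tilting objects arose in the categorification of cluster algebras \cite{BMRRT} and in higher Auslander-Reiten theory \cite{I}. Hypersurface singularities are a natural place to look for them. For an isolated hypersurface singularity $R$ of odd dimension, the stable category $\sCM(R)$ is 2-Calabi-Yau and 2-periodic, and a cluster tilting object relates it to the module category of a finite dimensional symmetric algebra.

For curves, the existence problem was solved by Burban, Iyama, Keller and Reiten \cite[Th.~1.5]{BIKR}: a reduced plane curve singularity has a cluster tilting object exactly when all its branches are smooth. Their theorem was extended to positive characteristic by Dao and Huneke \cite{DH}, and to maximal modifying modules over $cA_n$ singularities by Iyama and Wemyss \cite{IW}. For threefolds, a cluster tilting object exists exactly when there is a non-commutative crepant resolution \cite[Th.~5.4]{BIKR}. The examples include compound Du Val singularities with a small resolution and cones over cubic surfaces \cite{V1,V2}, and all examples are rational by a theorem of Stafford and Van den Bergh \cite{SV}.

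Kn\"orrer periodicity carries these results to every odd dimension. However, it preserves the corank of the Hessian, so it only reaches singularities of corank at most four. Beyond that range, as far as we know, there was neither an example nor a bound on the corank. One might guess that every example comes from a threefold. We show that this is false, and that the correct statement is that every example comes from a fivefold: \emph{the coranks that occur are exactly $0,1,\dots,5$.}

The upper bound comes from Hochschild homology. A non-commutative resolution is an ordinary algebra, so it has no Hochschild homology in negative degrees. This forces the vanishing of cohomology groups of differential forms on a commutative resolution. Results of Friedman and Laza \cite{FL} turn that vanishing into an inequality for the minimal exponent. The first case of the vanishing is rationality. For non-commutative resolutions that need not be crepant, rationality was known for surfaces and for standard graded rings, by work of Dao, Iyama, Takahashi and Vial \cite{DITV}.

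The examples are obtained by deforming the non-isolated singularity $xyz+G(u,v,w)$, where $G$ is a simple surface singularity. The idea comes from higher Teichm\"uller theory \cite{FG}. Matrix factorizations of $xyz$ are mirror to the three-punctured sphere \cite{AAEKO}, which is glued from two triangles. Keller and Liu \cite{KL} attached to a triangle and a Dynkin diagram a category with a cluster tilting object. Christ \cite{C} glued these objects over surfaces with boundary and without punctures. We use the same category for each triangle, and derive what we need about it from a theorem of Geiss, Leclerc and Schr\"oer \cite{GLS}. The new steps are the gluing at the punctures and the deformation to an isolated singularity.

Section~\ref{main} states the results, and section~\ref{obstruction} proves the upper bounds. Section~\ref{surface} collects facts about simple surface singularities. Section~\ref{central} constructs a non-commutative resolution of $xyz+G$, and section~\ref{deform} deforms it to a cluster tilting object.

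We work over $\C$. Modules are finitely generated right modules, and Cohen-Macaulay modules are maximal Cohen-Macaulay. Our general references are \cite{Y} for Cohen-Macaulay modules and \cite{AGV} for singularities.

\section{Main results}\label{main}

Let $R=\C[[x_0,\dots,x_d]]/(f)$ be an isolated hypersurface singularity, where $d\ge1$ and $f$ has order at least two. The \emph{corank} of $f$ is the corank of its Hessian matrix at the origin. The \emph{minimal exponent} $\me(f)$ is its smallest spectral number, normalized so that $\me(\sum x_i^{a_i})=\sum 1/a_i$. We use the following facts.
\begin{itemize}
\item The category $\sCM(R)$ is $(d-1)$-Calabi-Yau and $[2]\simeq\mathrm{id}$. It does not change when two squares of new variables are added to $f$ (Kn\"orrer periodicity). See \cite{Y} and \cite[Sec.~1]{BIKR}.
\item If $f$ has corank $c$, then in suitable coordinates it is the sum of a series $g$ of order at least three in $c$ variables and the squares of the other variables.
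\item The minimal exponent is additive for sums in disjoint variables \cite{AGV}, and $\me(g)\le c/\operatorname{ord}(g)$ \cite[Th.~E]{MP}. Therefore
\begin{equation}\label{corank}
\me(f)\le\frac{d+1}{2}-\frac{c}{6}.
\end{equation}
\end{itemize}

\begin{definition}
Let $R$ be a complete local ring, assumed Cohen-Macaulay in (a).
\begin{itemize}
\item[(a)] A module $M\in\CM(R)$ is \emph{$n$-cluster tilting} if each of the two conditions
\[\Ext^i_R(M,X)=0\ \ (0<i<n),\qquad \Ext^i_R(X,M)=0\ \ (0<i<n)\]
on $X\in\CM(R)$ is equivalent to $X\in\add M$. For $n=2$ we say \emph{cluster tilting}. If $R$ is Gorenstein, we use the same word for the image of $M$ in $\sCM(R)$.
\item[(b)] A faithful $R$-module $M$ \emph{gives a non-commutative resolution} if $\End_R(M)$ has finite global dimension \cite{DITV}.
\end{itemize}
\end{definition}

Our first result is proved in section~\ref{obstruction}.

\begin{theorem}\label{A}
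Let $R=\C[[x_0,\dots,x_d]]/(f)$ be an isolated hypersurface singularity such that $\sCM(R)$ has a cluster tilting object. Then $d$ is odd,
\[\me(f)>\frac{d-1}{2},\]
and $f$ has corank at most five.
\end{theorem}

The constant $(d-1)/2$ is optimal for every odd $d$. Indeed, $x_0^n+x_1^n+x_2^2+\dots+x_d^2$ has a cluster tilting object by \cite{BIKR}, and its minimal exponent is $(d-1)/2+2/n$.

To see that the bound on the corank is optimal, let $G(u,v,w)$ be one of the following polynomials, with Coxeter number $h$.
\[\begin{array}{|c|c|c|c|}\hline
\text{type}&G&h&\text{corank}\\ \hline\hline
A_n&u^{n+1}+v^2+w^2&n+1&0\text{ if }n=1,\ \ 1\text{ if }n\ge2\\ \hline
D_n\ (n\ge4)&u^{n-1}+uv^2+w^2&2n-2&2\\ \hline
E_6&u^4+v^3+w^2&12&2\\ \hline
E_7&u^3v+v^3+w^2&18&2\\ \hline
E_8&u^5+v^3+w^2&30&2\\ \hline
\end{array}\]
Sections~\ref{surface}--\ref{deform} contain the proof of the next theorem.

\begin{theorem}\label{B}
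For all integers $a,b\ge2$, the polynomial
\[f=xyz+(x+y)^{ah}+z^{bh}+G(u,v,w)\]
defines an isolated singularity $R$ of dimension five, and $\sCM(R)$ has a cluster tilting object. In types $D$ and $E$, the corank of $f$ is five.
\end{theorem}

Type $A$ gives coranks three and four. The curves $xy$, $x^2-y^4$ and $x^3-y^3$ give coranks zero, one and two. With Kn\"orrer periodicity we obtain the following.

\begin{corollary}\label{C}
There is an isolated hypersurface singularity of dimension $d\ge1$ and corank $c$ with a cluster tilting object if and only if $d$ is odd and $0\le c\le\min(5,d+1)$.
\end{corollary}

The conditions of Theorem~\ref{A} are not sufficient, as the curve $x^2+y^3$ shows. We do not obtain an explicit criterion for an individual singularity of corank three, four or five. For cones we do obtain one. We also obtain a statement about all Gorenstein rings, in which the reduction to hypersurfaces is due to Bergh \cite{Be}.

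\begin{corollary}\label{D}
\begin{itemize}
\item[(a)] An isolated hypersurface singularity of dimension $d$ defined by a homogeneous polynomial of degree $e\ge2$ has a cluster tilting object if and only if $d=1$, or $e=2$ and $d$ is odd, or $d=e=3$.
\item[(b)] Let $R$ be a complete non-regular Gorenstein isolated singularity of dimension $d\ge1$ with coefficient field $\C$. If $R$ has an $n$-cluster tilting module with $2\le n\ne d-1$, then $n=2$ and $R$ is a hypersurface of odd dimension and corank at most five.
\end{itemize}
\end{corollary}

Theorem~\ref{A} follows from a result on non-commutative resolutions. For modules that are locally free on the punctured spectrum, part (a) answers \cite[Question~3.1]{DITV} in the case of complex isolated singularities.

\begin{theorem}\label{E}
Let $R$ be a complete normal isolated singularity of dimension $d\ge2$ with coefficient field $\C$. Assume that some module which is locally free on the punctured spectrum gives a non-commutative resolution of $R$.
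\begin{itemize}
\item[(a)] $R$ is a rational singularity.
\item[(b)] If $R$ is the hypersurface defined by $f$, then $\me(f)>\lfloor d/2\rfloor$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{F}
\begin{itemize}
\item[(a)] A complete Cohen-Macaulay local ring with coefficient field $\C$, of dimension at least two and of finite Cohen-Macaulay type, is a rational singularity.
\item[(b)] An isolated hypersurface singularity of even dimension $d\ge2$ has a non-commutative resolution as in Theorem~\ref{E} if and only if it is simple.
\end{itemize}
\end{corollary}

\section{Non-commutative resolutions and the minimal exponent}\label{obstruction}

Let $R$ and the module $M$ be as in Theorem~\ref{E}. By \cite[Th.~3.8]{Ar}, $R$ is the completed local ring of an affine variety $X=\Spec A$ at a point $o$, and we may assume that $U=X\setminus\{o\}$ is smooth. By \cite[Th.~3]{El}, a module over $R$ which is locally free on the punctured spectrum descends to the henselization. So, after passing to an \'etale neighbourhood of $o$, we may regard $M$ as an $A$-module which is locally free of positive rank on $U$.

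The algebra $\Lambda=\End_A(M)$ has finite global dimension. At $o$ this can be tested after completion, and on $U$ it is locally a matrix algebra over a regular ring.

Choose a projective log resolution $\pi\colon Y\to X$ which is an isomorphism over $U$ and for which $\mathcal M=\pi^*M/\text{torsion}$ is locally free. To find one, resolve the closure of the graph of the map from $U$ to a Grassmannian defined by generators of $M$. Let $Z$ be the reduced exceptional divisor.

\begin{lemma}\label{HH}
The restriction map $H^q(Y,\Omega^p_Y)\to H^q(U,\Omega^p_U)$ is zero for $p<q$.
\end{lemma}

\begin{proof}
The algebra $\Lambda$ acts on $\mathcal M$. Consider the dg functors
\[\per Y\xrightarrow{\ \mathbf R\!\Hom_Y(\mathcal M,-)\ }\per\Lambda
\xrightarrow{\ -\otimes^{\mathbf L}_\Lambda\mathcal M|_U\ }\per U.\]
The first takes values in $D^b(\operatorname{mod}\Lambda)$ because $\pi$ is proper, and this category equals $\per\Lambda$ because the global dimension is finite. Evaluation gives a morphism from the composite to the restriction functor. It is an isomorphism by Morita theory, since $M$ is a progenerator on each affine open subset of $U$.

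Hence the restriction $HH_n(Y)\to HH_n(U)$ on Hochschild homology over $\C$ factors through $HH_n(\per\Lambda)=HH_n(\Lambda)$, which is zero for $n<0$. For a smooth variety $V$ we have
\[HH_n(\per V)\simeq\bigoplus_{p-q=n}H^q(V,\Omega_V^p),\]
compatibly with restriction to open subsets \cite{Ke,We}. The assertion follows.
\end{proof}

Let $\mathrm{Lk}$ be the link of $(X,o)$. We recall three facts from the Hodge theory of isolated singularities. They are collected, with the original references, in \cite[Sec.~2.1]{FL}.
\begin{itemize}
\item[(H1)] $H^q(Y,\Omega^p_Y(\log Z)(-Z))=0$ for $p+q>d$.
\item[(H2)] Put $\overline\Omega{}^p_Z=\Omega^p_Y/\Omega^p_Y(\log Z)(-Z)$. Then
\[H^q(\overline\Omega{}^p_Z)=\Gr_F^pH^{p+q}(Z),\qquad
H^q(\Omega^p_Y(\log Z)|_Z)=\Gr_F^pH^{p+q}(\mathrm{Lk}).\]
\item[(H3)] The morphism of mixed Hodge structures $H^n(Z)\to H^n(\mathrm{Lk})$ is surjective for $n\le d-1$.
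\end{itemize}

\begin{proposition}\label{vanish}
We have $H^q(Y,\Omega^p_Y(\log Z))=0$ if $p<q$ and $p+q\le d-1$.
\end{proposition}

\begin{proof}
The composite
\[H^q(Y,\Omega^p_Y)\to H^q(Y,\Omega^p_Y(\log Z))\to H^q(U,\Omega^p_U)\]
is zero by Lemma~\ref{HH}. We show that the first map is surjective and the second is injective.

Put $\mathcal Q=\Omega^p_Y(\log Z)/\Omega^p_Y$. There is an exact sequence
\[0\to\overline\Omega{}^p_Z\to\Omega^p_Y(\log Z)|_Z\to\mathcal Q\to0.\]
By (H2) and (H3), its first map is surjective on $H^q$, so its second map is zero on $H^q$. The map $H^q(Y,\Omega^p_Y(\log Z))\to H^q(\mathcal Q)$ factors through this zero map. This proves surjectivity.

The kernel of the restriction to $U$ is a quotient of $H^q_Z(Y,\Omega^p_Y(\log Z))$. This group is dual to $H^{d-q}(Y,\Omega^{d-p}_Y(\log Z)(-Z))$, which vanishes by (H1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{E}]
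(a) Take $p=0$ in Proposition~\ref{vanish}.

(b) We use the invariants
\[b^{p,q}=\dim H^q(Y,\Omega^p_Y(\log Z)(-Z)),\qquad
\ell^{p,q}=\dim\Gr_F^pH^{p+q}(\mathrm{Lk}),\]
and the following results of \cite[Th.~1.8, Th.~1.15, Lem.~2.5]{FL} on isolated hypersurface singularities.
\begin{itemize}
\item $X$ is $p$-rational if and only if $\me(f)>p+1$.
\item $X$ is $p$-rational if and only if it is $(p-1)$-rational and $b^{p,d-1-p}=\ell^{p,d-1-p}=0$.
\item If $X$ is $(p-1)$-rational, then it is $(p-1)$-Du Bois, and hence $b^{p,d-p}=0$.
\end{itemize}
We show by induction that $X$ is $p$-rational for $0\le p\le\lfloor d/2\rfloor-1$. The case $p=0$ is (a). Let $p\ge1$ and $q=d-1-p$, so that $d\ge4$ and $p<q$. By (H2) there is an exact sequence
\begin{multline*}
\Gr_F^pH^{d-2}(\mathrm{Lk})\to H^q(Y,\Omega^p_Y(\log Z)(-Z))\to H^q(Y,\Omega^p_Y(\log Z))\\
\to\Gr_F^pH^{d-1}(\mathrm{Lk})\to H^{q+1}(Y,\Omega^p_Y(\log Z)(-Z)).
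\end{multline*}
The first term vanishes because the link is $(d-2)$-connected. The third vanishes by Proposition~\ref{vanish}, and the fifth by induction. Thus $b^{p,q}=\ell^{p,q}=0$, and $X$ is $p$-rational.
\end{proof}

If $M$ is $n$-cluster tilting, then every Cohen-Macaulay module has a resolution of length at most $n-1$ by objects of $\add M$ which stays exact under $\Hom_R(M,-)$ \cite{I}. It follows that $\End_R(M)$ has finite global dimension. Indeed, a second syzygy over $\End_R(M)$ has the form $\Hom_R(M,N)$. Right $(\add M)$-approximations are surjective, so taking their kernels $d$ times replaces $N$ by a Cohen-Macaulay module. Over an isolated singularity, $M$ is also locally free on the punctured spectrum.

\begin{proof}[Proof of Theorem~\ref{A}]
If $d$ is even, then $\sCM(R)$ is 1-Calabi-Yau, so $\Ext^1_R(M,M)\ne0$ for every non-free $M\in\CM(R)$. Since $\sCM(R)\neq0$, there is no cluster tilting object. Thus $d$ is odd. The inequality is trivial for $d=1$, and follows from Theorem~\ref{E} for $d\ge3$. Now \eqref{corank} gives $c<6$.
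\end{proof}

\begin{proof}[Proof of Corollary~\ref{D}]
(a) Here $\me(f)=(d+1)/e$, so Theorem~\ref{A} leaves only the listed cases. Existence in the first two follows from \cite[Th.~1.5]{BIKR} and Kn\"orrer periodicity. In the third it follows from \cite[Sec.~7]{V2} and \cite[Th.~5.4]{BIKR}.

(b) Let $M$ be $n$-cluster tilting. Since $\sCM(R)$ is $(d-1)$-Calabi-Yau, comparing the two conditions that define $\add M$ shows that it is stable under $[d-1-n]$. Hence $M$ has bounded Betti numbers. So does the residue field, since a high syzygy of it has a finite resolution by $\add M$. Thus $R$ is a hypersurface. Now $\Ext^2_R(M,M)=\underline{\End}_R(M)\ne0$ forces $n=2$, and Theorem~\ref{A} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{F}]
(a) The ring is an isolated singularity by Auslander's theorem \cite[Th.~4.22]{Y}, and hence normal. An additive generator of $\CM(R)$ is 1-cluster tilting, so Theorem~\ref{E}(a) applies.

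(b) Simple singularities have finite Cohen-Macaulay type, and hence such a resolution. Conversely, $\me(f)>d/2$ and \eqref{corank} give $c\le2$. So $f$ is the sum of a series $g$ in three variables and $d-2$ squares, with $\me(g)>1$. Then $g$ defines a rational double point, and $f$ is simple.
\end{proof}

\section{Simple surface singularities}\label{surface}

A \emph{matrix factorization} of an element $g$ of a regular ring is a $\Z/2$-graded free module $F$ of finite rank with an odd endomorphism $\delta$ such that $\delta^2=g$. We write $\cHom(F,W)$ for the $\Z/2$-graded complex of maps, $H^i(F,W)$ for its cohomology, and $\MF(g)$ for the homotopy category. Over a local ring, we identify $\MF(g)$ with the stable category of Cohen-Macaulay modules, so that $H^0=\underline{\Hom}$ and $H^1=\Ext^1$. Tensor products follow the Koszul sign rule. The factorization of rank one with basis $e_0,e_1$ and with $e_1\mapsto\xi e_0$, $e_0\mapsto\zeta e_1$ is denoted by $(\xi,\zeta)$.

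Put $Q=\C[[u,v,w]]$ and $\cE=\MF(G)$. Let $E$ be the direct sum of the indecomposable objects of $\cE$, one from each isomorphism class. Then $E[1]\simeq E$, and $\Pi=\End_\cE(E)$ is the preprojective algebra of the Dynkin diagram \cite{AR}. We identify $\cE$ with the category of projective $\Pi$-modules.

A \emph{lift} of a factorization $(F,\delta)$ of $G$ is a factorization $(F[[s]],\delta(s))$ of $G+s^h$ with $\delta(0)=\delta$. The following lemma is a standard consequence of simultaneous resolution.

\begin{lemma}\label{lift}
There is a factorization $\wt E$ of $G+s^h$ with $H^1(\wt E,\wt E)=0$ such that the following hold for $i=0,1$.
\begin{itemize}
\item[(a)] Every factorization of $G$ has a lift in $\add\wt E[i]$.
\item[(b)] Every closed even map between factorizations of $G$ extends to a closed even map between any given lifts in $\add\wt E[i]$.
\end{itemize}
\end{lemma}

\begin{proof}
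Let $\mathfrak h$ be the Cartan subalgebra and $W$ the Weyl group. The semiuniversal deformation of $G$ has the graded base $\mathfrak h/W$, and its pull-back to $\mathfrak h$ has a simultaneous minimal resolution \cite{Br}. Take an eigenvector of a Coxeter element with eigenvalue $e^{2\pi\sqrt{-1}/h}$. All basic invariants vanish on it except the one of degree $h$. The family over the line that it spans is therefore $G+s^h$. We obtain a resolution $\mathcal Y$ of this threefold whose fibre $\mathcal Y_0$ over $s=0$ is the minimal resolution of $\Spec Q/(G)$.

The indecomposable Cohen-Macaulay $Q/(G)$-modules, including the free one, are the global sections of the tautological bundles $\mathcal V_m$ on $\mathcal Y_0$. Their sum $\mathcal V$ satisfies $\Ext^1(\mathcal V,\mathcal V)=0$ and $\End(\mathcal V)=\End(H^0(\mathcal V))$ \cite{V1}. Since $H^2$ vanishes on $\mathcal Y_0$, each $\mathcal V_m$ extends to a bundle $\wt{\mathcal V}_m$ on $\mathcal Y$, by Grothendieck's existence theorem. Let $\wt{\mathcal V}$ be their sum. By Nakayama's lemma, $\Ext^1(\wt{\mathcal V},\wt{\mathcal V})=0$.

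It follows that $N=H^0(\wt{\mathcal V})$ is Cohen-Macaulay, that $N/sN=H^0(\mathcal V)$ summand by summand, and that every endomorphism of $N/sN$ lifts to $N$. So $s$ acts injectively on $\Ext^1(N,N)$. This module has finite length and hence vanishes. Let $\wt E$ be the factorization corresponding to $N$.

Every factorization of $G$ is a direct sum of trivial factorizations and summands of $E$. This proves (a) for $i=0$, and shifting gives the case $i=1$. For (b), the obstruction to lifting a homotopy class lies in $H^1$ between the two lifts, which is zero, and null-homotopic maps always lift.
\end{proof}

We now introduce the category of a triangle. An object $X$ of $\cH$ is a factorization $X_2$ of $G$ together with a subfactorization $X_0$ such that $X_1=X_2/X_0$ is free. The complex of maps from $X$ to $Y$ is the subcomplex of $\cHom(X_2,Y_2)$ formed by the maps sending $X_0$ into $Y_0$. Its cohomology is denoted by $H^*_\cH(X,Y)$, and $\Hom_\cH=H^0_\cH$. Then $\cH$ is a Hom-finite Krull-Schmidt triangulated category. We call $X_0,X_1,X_2$ the \emph{vertices} of $X$. They are exact functors $\cH\to\cE$.

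Splitting $X_2$ as a graded module exhibits it as the cone of a closed even map $\phi_X\colon X_1[-1]\to X_0$. There is a long exact sequence
\begin{equation}\label{les}
\cdots\to H^i(X_1,Y_0)\to H^i_\cH(X,Y)\to H^i(X_0,Y_0)\oplus H^i(X_1,Y_1)\to\cdots
\end{equation}
whose connecting map is induced by $\phi_X$ and $\phi_Y$. It shows that the functor $X\mapsto\phi_X$ from $\cH$ to the category of morphisms of $\cE$ is full and reflects isomorphisms. This functor is also dense.

For $P\in\cE$ and $i=0,1,2$ there is an object $A_i(P)$ with
\[\Hom_\cH(A_i(P),Y)\simeq\Hom_\cE(P,Y_i).\]
Namely, $A_0(P)$ is the pair $P\subset P$, the object $A_2(P)$ is the pair $0\subset P$, and the third is defined by the triangle
\begin{equation}\label{edgetriangle}
A_1(P)\to A_2(P)\to A_0(P)\to A_1(P)[1],
\end{equation}
whose middle map is the identity of $P$. We call the direct sums of such objects \emph{edge objects}.

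A morphism in $\cH$ is a \emph{deflation} if it is a split epimorphism on all three vertices. Equivalently, every map from an edge object to its target factors through it. In particular, every object receives a deflation from an edge object. Finally, put
\[\EE(X,Y)=\operatorname{Ker}\Bigl(H^1_\cH(X,Y)\to\bigoplus_{i=0}^2H^1(X_i,Y_i)\Bigr).\]

The next result is known from \cite{KL,C}. We give a direct proof in the form that we need.

\begin{proposition}\label{triangle}
There is a basic object $T\in\cH$ with the following properties.
\begin{itemize}
\item[(a)] $\add T$ contains the edge objects, and $\EE(T,T)=0$.
\item[(b)] Every $Y\in\cH$ lies in a triangle $T^1\to T^0\to Y\to T^1[1]$ in which $T^0,T^1\in\add T$ and $T^0\to Y$ is a right $(\add T)$-approximation.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\mathsf m(X)$ be the $\Pi$-module $\Cok\phi_X$. We first show that
\begin{equation}\label{Ext}
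\EE(X,Y)\simeq\Ext^1_\Pi(\mathsf m(X),\mathsf m(Y)).
\end{equation}
By \eqref{les}, the elements of $H^1_\cH(X,Y)$ which vanish on the vertices $0$ and $1$ form the cokernel of
\[\Hom_\Pi(X_0,\mathsf m(Y))\to\Hom_\Pi(X_1[-1],\mathsf m(Y)).\]
Since $\mathsf m(Y)$ embeds in $Y_2$, the class of a map $X_1[-1]\to\mathsf m(Y)$ vanishes on the vertex $2$ exactly when its composite with $X_2[-1]\to X_1[-1]$ is zero. The sequence $X_2[-1]\to X_1[-1]\to X_0$ begins a projective resolution of $\mathsf m(X)$, so \eqref{Ext} follows.

A map of projective $\Pi$-modules is a direct sum of a minimal presentation of a module without projective summands and maps of the forms $0\to P$, $P=P$, $P\to0$. Hence the indecomposable objects of $\cH$ other than edge objects correspond, under $\mathsf m$, to the non-projective indecomposable $\Pi$-modules.

By \cite[Th.~2.2]{GLS}, there is a $\Pi$-module $V$ with $\add V=\{N\mid\Ext^1_\Pi(V,N)=0\}$. Let $T$ be the sum of the indecomposable objects $X$ with $\mathsf m(X)\in\add V$. Then (a) holds, and $\EE(T,X)=0$ implies $X\in\add T$.

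For (b), complete a right approximation $T^0\to Y$ to a triangle, and let $\xi\in\EE(T,T^1)$. Its composite with $T^1[1]\to T^0[1]$ lies in $\EE(T,T^0)=0$. So $\xi$ factors through $Y\to T^1[1]$. Every map $T\to Y$ factors through $T^0$, so $\xi=0$. Thus $T^1\in\add T$.
\end{proof}

\section{A non-isolated singularity of dimension five}\label{central}

Put $S_0=\C[[x,y,z,u,v,w]]$, $f_0=xyz+G$ and $R_0=S_0/(f_0)$. The singular locus of $R_0$ is the union of the $x$-, $y$- and $z$-axes.

Let $B=\C[x,y,z]$. On the free module with even generator $e_0$ and odd generator $e_1$, define odd operators by
\[\theta e_1=e_0,\qquad\theta'e_0=ze_1,\qquad\theta e_0=\theta'e_1=0.\]
Then $\theta^2=\theta'^2=0$ and $\theta\theta'+\theta'\theta=z$. Consider the decreasing chain of lattices
\[L^{2n}=z^n(Be_0\oplus Be_1),\qquad L^{2n+1}=z^n(Be_0\oplus Bze_1)\qquad(n\in\Z).\]
Both $\theta$ and $\theta'$ map $L^i$ into $L^{i+1}$. The operator $x\theta+y\theta'$ makes each $L^i$ a factorization of $xyz$, with
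\[L^i\simeq(x,yz)\ \text{ for even }i,\qquad L^i\simeq(xz,y)\ \text{ for odd }i.\]
A direct computation shows that the following modules are concentrated in even degree:
\begin{equation}\label{HomL}
H^*(L^0,L^0)=B/(x,yz),\quad H^*(L^1,L^1)=B/(xz,y),\quad H^*(L^{i+1},L^i)=B/(x,y).
\end{equation}
The last one is generated by the inclusion.

For $j=0,1$ define an exact functor $\Phi_j\colon\cH\to\MF(f_0)$ by
\[\Phi_jX=X_0\otimes L^j+X_2\otimes L^{j+1}\ \subset\ X_2\otimes L^j,\]
with scalars extended to $S_0$. Thus $\Phi_jX$ is an extension of $X_1\otimes L^{j+1}$ by $X_0\otimes L^j$. These two functors correspond to the two triangles of the sphere.

\begin{lemma}\label{Hom}
Let $X,Y\in\cH$ and $j,k\in\{0,1\}$.
\begin{itemize}
\item[(a)] If $\EE(X,Y)=0$, then $H^1(\Phi_jX,\Phi_kY)$ has no non-zero submodule of finite length.
\item[(b)] Let $Y'\to Y$ be a deflation. The cokernel of
\[H^0(\Phi_jX,\Phi_kY')\to H^0(\Phi_jX,\Phi_kY)\]
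is zero if $j\ne k$. If $j=k$, then $\Phi_j$ identifies it with the cokernel of $\Hom_\cH(X,Y')\to\Hom_\cH(X,Y)$.
\end{itemize}
\end{lemma}

\begin{proof}
We compute over $Q[x,y,z]$ and pass to the flat extension $S_0$ at the end. Introduce a $\Z^2$-grading by
\[\deg y=(1,0),\qquad\deg z=(0,1),\qquad\deg x=\deg e_1=(-1,-1),\]
with $e_0$, $Q$, $X_2$ and $Y_2$ in degree zero. All differentials have degree zero.

The complex $\cHom(\Phi_jX,\Phi_kY)$ has a filtration, natural in $X$ and $Y$, with the four subquotients
\[\cHom(X_\alpha,Y_\beta)\otimes_\C\cHom(L^{j+\alpha},L^{k+\beta}),\qquad\alpha,\beta\in\{0,1\}.\]
By \eqref{HomL}, the space $H^*(L^i,L^{i'})$ has a basis formed by multiplication with the following elements:
\begin{itemize}
\item $z^n$ for $2n\ge i'-i$;
\item $z^ny^m$ for $m\ge1$, if $i$ is even and $i'-i=2n$;
\item $z^nx^m$ for $m\ge1$, if $i$ is odd and $i'-i=2n$.
\end{itemize}
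We now determine each homogeneous component of $H^*(\Phi_jX,\Phi_kY)$.

Consider a degree whose first coordinate is positive. Only the subquotient with $j+\alpha$ and $k+\beta$ both even can have cohomology in this degree. So the component is zero or naturally isomorphic to $H^*(X_\alpha,Y_\beta)$. It embeds in the localization at $y$, where the other three subquotients become acyclic. If the first coordinate is negative, the same holds with ``odd'' and $x$ in place of ``even'' and $y$.

In degree $(0,n)$, consider the subcomplex of all maps $\xi\otimes z^n$, with $\xi\in\cHom(X_2,Y_2)$, which send $\Phi_jX$ into $\Phi_kY$. Its inclusion is a quasi-isomorphism, since it is one on each subquotient. Put $l=2n+j-k$. The condition on $\xi$ is that its component $X_\alpha\to Y_\beta$ vanishes unless $\beta-\alpha\le l$. There are four cases.
\begin{itemize}
\item If $l\ge1$, we get $H^*(X_2,Y_2)$, which embeds in the localization at $z$.
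\item If $l=0$, that is, if $j=k$ and $n=0$, we get $H^*_\cH(X,Y)$, embedded by $\Phi_j$. Localizing at $x$, $y$ and $z$ gives the maps induced on the three vertices.
\item If $l=-1$, we get $H^*(X_1,Y_0)$. Here $z^n\colon L^{j+1}\to L^k$ is an isomorphism, so this space embeds in the localization at $y$ if $k=0$, and at $x$ if $k=1$.
\item If $l\le-2$, we get zero.
\end{itemize}

Hence the $(x,y,z)$-torsion submodule of $H^1(\Phi_jX,\Phi_kY)$ is $\EE(X,Y)$ for $j=k$, and zero for $j\ne k$. Torsion submodules commute with flat base change, and (a) follows.

A deflation induces a surjection on every component except the one with $l=0$. So the cokernel in (b) is as stated. It is killed by $(x,y,z)$, and is therefore unchanged by passing to $S_0$.
\end{proof}

We also need to know how the edges of the two triangles fit together. Over $\C[[x,y,z]]$, put
\[K_x=(x,yz),\qquad K_y=(y,xz),\qquad K_z=(z,xy),\qquad\mathbf K=K_x\oplus K_y\oplus K_z.\]
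The inclusions $L^1\subset L^0$ and $L^2\subset L^1$ give two triangles in $\MF(xyz)$. They correspond to the exact sequences
\[0\to B/(z)\xrightarrow{x}B/(xz)\to B/(x)\to0,\qquad
0\to B/(x)\xrightarrow{z}B/(xz)\to B/(z)\to0.\]
Up to shifts, each triangle has the terms $K_x,K_y,K_z$, and their cyclic orders are opposite. The functor $\Phi_j$ sends \eqref{edgetriangle} to the tensor product of $P$ with the $j$-th of these triangles ($j=0,1$).

\begin{lemma}\label{edges}
Let $K$ be one of $K_x,K_y,K_z$. For $j=0,1$, let $K^{(j)}\to K$ be the map ending at $K$ in the $j$-th triangle, suitably shifted. Let $U_j$ be the image of $H^*(\mathbf K,K^{(j)})$ in $H^*(\mathbf K,K)$. Then
\[H^*(\mathbf K,K)=\C\,\mathrm{id}_K\oplus U_0\oplus U_1.\]
\end{lemma}

\begin{proof}
For $\{\lambda,\mu,\nu\}=\{x,y,z\}$ we have $H^*(K_\mu,K_\nu)\simeq\C[[\lambda]]$ by \eqref{HomL} and symmetry. The two exact sequences show that the six maps in the two triangles generate these six modules. The composite $K_x\to K_y\to K_x$ of the generators is $z$, and the composite $K_z\to K_y\to K_x$ is zero. The same holds, up to units, after permuting the variables.

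For $K=K_x$, the two images are therefore
\[H^*(K_y,K_x)\oplus z\C[[z]]\quad\text{and}\quad H^*(K_z,K_x)\oplus y\C[[y]].\]
Since $H^*(K_x,K_x)=\C[[y,z]]/(yz)$, the assertion follows. The other cases are symmetric.
\end{proof}

Take $T$ as in Proposition~\ref{triangle}. Regarding factorizations as Cohen-Macaulay modules, put
\[\bT=\Phi_0T\oplus\Phi_1T,\qquad M_0=R_0\oplus\bT,\qquad\Lambda_0=\End_{R_0}(M_0).\]

\begin{theorem}\label{gldim}
The algebra $\Lambda_0$ has finite global dimension.
\end{theorem}

\begin{proof}
We view $\Lambda_0$-modules as contravariant functors on $\add M_0$. Call a module \emph{perfect} if it has finite projective dimension. Call it \emph{interior} if it vanishes on $R_0$ and on $E\otimes\mathbf K$. Note that $\add(E\otimes\mathbf K)$ consists of the sums of images of edge objects. It suffices to show that all simple modules are perfect.

\smallskip
(i) \emph{For every morphism $g\colon Y'\to Y$ in $\cH$, the module}
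\[C_j(g)=\Cok\bigl(H^0(\bT,\Phi_jY')\to H^0(\bT,\Phi_jY)\bigr)\]
\emph{is perfect.}

Complete $g$ to a triangle $Y''\to Y'\to Y\to Y''[1]$. After adding free summands, its image under $\Phi_j$ is a short exact sequence of $R_0$-modules. This gives an exact sequence
\begin{multline*}
0\to\Hom_{R_0}(M_0,\Phi_jY'')\to\Hom_{R_0}(M_0,\Phi_jY')\\
\to\Hom_{R_0}(M_0,\Phi_jY)\to C_j(g)\to0.
\end{multline*}
Apply this first to the approximation in Proposition~\ref{triangle}(b). It is a deflation, and $C_j(g)=0$ by Lemma~\ref{Hom}(b). So $\Hom_{R_0}(M_0,\Phi_jY)$ is perfect for every $Y\in\cH$. The same sequence now proves (i) for arbitrary $g$.

\smallskip
(ii) \emph{Interior modules have finite length and are perfect.}

Let $\overline\Lambda$ be the quotient of $H^0(\bT,\bT)$ by the maps factoring through $\add(E\otimes\mathbf K)$. Interior modules are the $\overline\Lambda$-modules. Apply Lemma~\ref{Hom}(b) to a deflation from an edge object to $T$. We find that $\Phi_0$ and $\Phi_1$ induce a surjection
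\[\End_\cH(T)\times\End_\cH(T)\to\overline\Lambda.\]
It kills the idempotents of the edge summands. So $\overline\Lambda$ is finite dimensional, and it has at most one simple module for each pair $(j,V)$, where $V$ is an indecomposable summand of $T$ which is not an edge object.

Given such a pair, let $g\colon T'\to V$ be a right almost split map in $\add T$. Every map from an edge object to $V$ factors through $g$, so $g$ is a deflation. By Lemma~\ref{Hom}(b), the module $C_j(g)$ is one-dimensional on $\Phi_jV$, and vanishes on $\Phi_kV'$ for every other pair consisting of $k\in\{0,1\}$ and an indecomposable summand $V'$ of $T$. These modules are therefore all the simple $\overline\Lambda$-modules. They are perfect by (i).

\smallskip
(iii) \emph{The simple modules belonging to the summands of $E\otimes\mathbf K$ are perfect.}

Such a summand has the form $P\otimes K$, with $P\in\cE$ indecomposable and $K$ as in Lemma~\ref{edges}. Its endomorphism ring $H^0(P,P)\otimes H^0(K,K)$ is local. Let $P'\to P$ be right almost split in $\cE$, and put $N=H^0(\bT,P\otimes K)$. Let $I\subset N$ be the image induced by $P'\otimes K\to P\otimes K$. For $j=0,1$, let $I_j\subset N$ be the image induced by
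\[(P'\otimes K)\oplus(P\otimes K^{(j)})\to P\otimes K.\]
This map is the image under $\Phi_j$ of a morphism between edge objects. So $N/I_0$ and $N/I_1$ are perfect by (i), and so is $N/I$ for the same reason. Consider the exact sequence
\begin{equation}\label{MV}
0\to(I_0\cap I_1)/I\to N/I\to N/I_0\oplus N/I_1\to N/(I_0+I_1)\to0.
\end{equation}

Let $\Sigma$ be the cokernel of $H^*(E,P')\to H^*(E,P)$. Its even part is one-dimensional. By the K\"unneth formula, the values of $N/I$ and $I_j/I$ on $E\otimes\mathbf K$ are the even parts of
\[\Sigma\otimes H^*(\mathbf K,K)\qquad\text{and}\qquad\Sigma\otimes U_j.\]
Lemma~\ref{edges} now shows that $(I_0\cap I_1)/I$ is interior, and that $N/(I_0+I_1)$ is one-dimensional on $E\otimes\mathbf K$.

By (ii) and \eqref{MV}, the module $N/(I_0+I_1)$ is perfect. Its top is the simple module belonging to $P\otimes K$, and its radical is interior. So this simple module is perfect.

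\smallskip
(iv) \emph{The simple module belonging to $R_0$ is perfect.}

Let $N$ be any module vanishing on $R_0$. Its Koszul complex on generators of the maximal ideal of $R_0$ has homology of finite length, which also vanishes on $R_0$. So this complex is perfect by (ii) and (iii). Its derived tensor product with $\Lambda_0/\operatorname{rad}\Lambda_0$ is a direct sum of shifts of $N\otimes^{\mathbf L}_{\Lambda_0}\Lambda_0/\operatorname{rad}\Lambda_0$. Hence $N$ is perfect.

Evaluation at $R_0$ identifies $D^b(\operatorname{mod}R_0)$ with the Verdier quotient of $D^b(\operatorname{mod}\Lambda_0)$ by the complexes whose cohomology vanishes on $R_0$ \cite[Th.~3.2]{Mi}. We have just seen that these complexes lie in $\per\Lambda_0$. So $\per\Lambda_0$ is the inverse image of a thick subcategory of $D^b(\operatorname{mod}R_0)$, and that subcategory contains $M_0$.

It remains to see that it contains the residue field. In $\MF(f_0)$ the residue field is, up to shift, the Koszul factorization on the six variables. This is the tensor product of $P\otimes K_x$ with the Koszul complex on $y,z$, where $P$ is the Koszul factorization of $G$. It is obtained from $P\otimes K_x\in\add\bT$ by taking two cones.
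\end{proof}

\section{Deformation to an isolated singularity}\label{deform}

Fix $a,b\ge2$, and put $p=ah$, $r=bh$ and $\sigma=x+y$. Over $S=S_0[[\eps]]$ consider
\[\wt f=xyz+\eps^h(\sigma^p+z^r)+G.\]
We deform $\bT$ to a factorization of $\wt f$. For this we fix $X\in\cH$ and $j\in\{0,1\}$, and write $X_2=(F,\delta)$.

By Lemma~\ref{lift}, we can choose two lifts of $\delta$.
\begin{itemize}
\item The lift $\delta_1(s)$ preserves $X_0[[s]]$, and induces on $X_\alpha$ a lift $\wt X_\alpha\in\add\wt E[j+\alpha]$ for $\alpha=0,1$. To obtain it, lift $X_1[-1]$ and $X_0$ to $\add\wt E[j]$ and extend $\phi_X$.
\item The lift $\delta_2(s)$ defines an object $\wt X_2\in\add\wt E$. It need not preserve $X_0[[s]]$.
\end{itemize}
Extend scalars to $S$, and put
\[\Delta_1=\delta_1(\eps\sigma^a)-\delta,\qquad\Delta_2=\delta_2(\eps z^b)-\delta,\qquad\wt\delta=\delta+\Delta_1+\Delta_2.\]
Then $\Delta_1\in\eps\sigma^2\End(F)$ and $\Delta_2\in\eps z^2\End(F)$. Hence
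\[\wt\delta^{\,2}=G+\eps^h(\sigma^p+z^r)+z\sigma^2\kappa,\]
where $z\sigma^2\kappa=\Delta_1\Delta_2+\Delta_2\Delta_1$ and $\kappa\in\eps^2z\End(F)$. This equation shows that $\kappa$ commutes with $\wt\delta$.

The error term can be absorbed into $x$ and $y$. Let $\eta=\kappa+\kappa^2+2\kappa^3+\cdots$ be the power series in $\kappa$ with $\eta-\eta^2=\kappa$. It is even, lies in $\eps^2z\End(F)$, and commutes with $\wt\delta$. Put
\[D=\wt\delta\otimes1+(x-\sigma\eta)\otimes\theta+(y-\sigma\eta)\otimes\theta'.\]
Since $(x-\sigma\eta)(y-\sigma\eta)=xy-\sigma^2\kappa$, we get $D^2=\wt f$.

Let $\Psi=\Phi_jX\otimes_{S_0}S$, as a graded module. It lies between $F\otimes L^{j+1}$ and $F\otimes L^j$. So it is preserved by $\End(F)\otimes\theta$, by $\End(F)\otimes\theta'$ and by $z\End(F)\otimes1$. It is also preserved by $\delta_1(\eps\sigma^a)\otimes1$. Therefore $D$ preserves $\Psi$, and
\begin{align}
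D&\equiv\delta_1(\eps\sigma^a)\otimes1+x\theta+y\theta'&&\text{modulo }\eps z\End(\Psi),\label{cong1}\\
D&\equiv\delta_2(\eps z^b)\otimes1+x\theta+y\theta'&&\text{modulo }\eps\sigma\End(\Psi)[z^{-1}].\label{cong2}
\end{align}
Thus $(\Psi,D)$ is a factorization of $\wt f$ which reduces to $\Phi_jX$ modulo $\eps$. Let $\wt\bT$ be the direct sum of the two factorizations obtained from $X=T$ with $j=0$ and $j=1$.

To identify $\wt\bT$ along the three axes, we use a version of Maranda's lemma.

\begin{lemma}\label{Maranda}
Let $D,D'$ be two factorizations of the same element on a graded free module $\Psi$ over a regular local ring with maximal ideal $\mathfrak n$. Assume that $t\ne0$ acts null-homotopically on $(\Psi,D')$, and that $D-D'\in t\mathfrak n\End(\Psi)$. Then $(\Psi,D)\simeq(\Psi,D')$.
\end{lemma}

\begin{proof}
Write $D-D'=t\rho$ and $t=D'\gamma+\gamma D'$. From $D^2=D'^2$ we get $D\rho+\rho D'=0$. Hence
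\[D(1+\rho\gamma)-(1+\rho\gamma)D'=t\rho-\rho(D'\gamma+\gamma D')=0.\]
The map $1+\rho\gamma$ is invertible because $\rho\in\mathfrak n\End(\Psi)$.
\end{proof}

\begin{proposition}\label{rigid}
We have $H^1(\wt\bT,\wt\bT)=0$.
\end{proposition}

\begin{proof}
Put $N=H^1(\wt\bT,\wt\bT)$. The long exact sequence for multiplication by $\eps$ embeds $N/\eps N$ in $H^1(\bT,\bT)$. The latter is supported on the three axes, and has no non-zero submodule of finite length by Lemma~\ref{Hom}(a). By Nakayama's lemma, it suffices to show that $N$ vanishes at the generic points of the three axes in $\{\eps=0\}$.

Let $S'$ be the completed local ring of $S$ at one of these points. In each case we show that, over $S'$, both summands $(\Psi,D)$ of $\wt\bT$ lie in $\add(\wt E\otimes K)$ for one and the same factorization $K$ of rank one.

\smallskip
\emph{The $y$-axis.} Here $y$ is a unit. Put $x'=x+\eps^hz^{r-1}/y$ and
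\[D'=\delta_1(\eps\sigma^a)\otimes1+x'\theta+y\theta'.\]
Then $D'^2=\wt f$, and $D-D'\in\eps z\End(\Psi)$ by \eqref{cong1}. With the differential $x'\theta+y\theta'$, the odd lattices are contractible and the even ones are isomorphic to $K=(x',yz)$. So $(\Psi,D')$ is homotopy equivalent to $\wt X_\alpha\otimes K$, where $j+\alpha$ is even. It therefore lies in $\add(\wt E\otimes K)$, with $s=\eps\sigma^a$. As $z$ acts null-homotopically on $K$, Lemma~\ref{Maranda} gives $(\Psi,D)\simeq(\Psi,D')$.

\smallskip
\emph{The $x$-axis.} Put $y'=y+\eps^hz^{r-1}/x$ and use $x\theta+y'\theta'$. Now the even lattices are contractible. The same argument shows that $(\Psi,D)$ lies in $\add(\wt E\otimes K)$, with $K=(xz,y')[1]$ and $s=\eps\sigma^a$.

\smallskip
\emph{The $z$-axis.} Here $z$ is a unit, so $\Psi=F\otimes L^0$ for both values of $j$. Choose $\eta'\in\eps S'$ with $\eta'-\eta'^2=-\eps^h\sigma^{p-2}/z$. Put $x'=x-\sigma\eta'$, $y'=y-\sigma\eta'$ and
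\[D'=\delta_2(\eps z^b)\otimes1+x'\theta+y'\theta'.\]
Then $D'^2=\wt f$, and $D-D'\in\eps\sigma\End(\Psi)$ by \eqref{cong2}. We have $(\Psi,D')=\wt X_2\otimes K$, with $K=(x',y'z)$ and $s=\eps z^b$. Since $x'+y'=\sigma(1-2\eta')$, the element $\sigma$ acts null-homotopically on $K$. Again Lemma~\ref{Maranda} gives $(\Psi,D)\simeq(\Psi,D')$.

\smallskip
In each case the two entries of $K$ form a regular sequence, and generate the ideal $J=(x,z)$, $(y,z)$ or $(x,y)$ respectively. So $\cHom(K,K)$ is quasi-isomorphic to $S'/J$, placed in even degree. Tensoring with a complex of free modules over a regular ring preserves quasi-isomorphisms. Therefore
\[\cHom(\wt E\otimes K,\wt E\otimes K)\simeq\cHom(\wt E,\wt E)\otimes_{Q[[s]]}S'/J.\]
The ring $S'/J$ is regular with parameters $u,v,w,\eps$, and $s$ maps to a unit multiple of $\eps$. So it is flat over $Q[[s]]$. The odd cohomology now vanishes because $H^1(\wt E,\wt E)=0$.
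\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
We first check that $f=xyz+\sigma^p+z^r+G$ has an isolated singularity. Note that $p,r\ge4$. At a critical point of $xyz+\sigma^p+z^r$ we have $z(x-y)=0$. If $z=0$ or $x=y=0$, the point is the origin. Otherwise $x=y\ne0$, and $z$ is a fixed non-zero multiple of $x^{p-2}$. The equation $x^2=-rz^{r-1}$ then has finitely many solutions, since $(p-2)(r-1)>2$. The corank of $f$ is three more than that of $G$.

Put $\wt R=S/(\wt f)$, $\wt M=\wt R\oplus\wt\bT$ and $\wt\Lambda=\End_{\wt R}(\wt M)$. By Proposition~\ref{rigid} we have $\Ext^1_{\wt R}(\wt M,\wt M)=0$. Applying $\Hom_{\wt R}(\wt M,-)$ to the exact sequence
\[0\to\wt M\xrightarrow{\eps}\wt M\to M_0\to0\]
shows that $\eps$ is regular on $\wt\Lambda$ and that $\wt\Lambda/\eps\wt\Lambda=\Lambda_0$. Since $\eps$ is central and lies in the radical, Theorem~\ref{gldim} shows that $\wt\Lambda$ has finite global dimension.

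Let $\Bbbk$ be an algebraic closure of $\C((\eps))$. Put
\[R'=\Bbbk[[x,y,z,u,v,w]]/(\wt f),\qquad M=\wt M\otimes_{\wt R}R'.\]
The ring $R'$ is obtained from $\wt R$ by localizing at $(x,y,z,u,v,w)$, extending the residue field separably, and completing. These flat operations preserve finite global dimension of module-finite algebras (compare \cite[Sec.~3]{DITV}). Hence $M$ is a Cohen-Macaulay generator, $\Ext^1_{R'}(M,M)=0$, and $\End_{R'}(M)$ has finite global dimension.

Since $2r+p\ne pr$, there is $\tau\in\Bbbk$ with $\tau^{2r+p-pr}=\eps^h$. Substitute $\tau^rx,\tau^ry,\tau^pz$ for $x,y,z$, and rescale $u,v,w$ using the weighted homogeneity of $G$. This turns $\wt f$ into $\tau^{2r+p}f$. The field $\Bbbk$ is algebraically closed of characteristic zero and has the cardinality of $\C$, so it is isomorphic to $\C$. As $f$ has integer coefficients, we obtain a ring isomorphism $R'\simeq R$. We regard $M$ as an $R$-module through it.

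It remains to show that $M$ is cluster tilting. Let $N_0\in\CM(R)$ satisfy $\Ext^1_R(M,N_0)=0$. Successive right $(\add M)$-approximations give exact sequences
\[0\to N_{i+1}\to M^i\to N_i\to0\]
in $\CM(R)$ with $M^i\in\add M$, and $\Ext^1_R(M,N_i)=0$ for all $i$. Since the global dimension of $\End_R(M)$ is finite, $N_i\in\add M$ for large $i$.

Suppose that $N_{i+1}\in\add M$. As $\sCM(R)$ is 2-Calabi-Yau, $\Ext^1_R(N_i,N_{i+1})$ is dual to $\Ext^1_R(N_{i+1},N_i)=0$. So the sequence splits, and $N_i\in\add M$. By descending induction, $N_0\in\add M$. The other orthogonality condition is equivalent to this one by the same duality.
\end{proof}

\begin{thebibliography}{BMRRT}

\bibitem[AAEKO]{AAEKO} M. Abouzaid, D. Auroux, A. Efimov, L. Katzarkov, D. Orlov, \emph{Homological mirror symmetry for punctured spheres}, J. Amer. Math. Soc. 26 (2013).

\bibitem[AGV]{AGV} V. Arnold, S. Gusein-Zade, A. Varchenko, \emph{Singularities of differentiable maps}, vols. I and II, Birkh\"auser, 1985 and 1988.

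\bibitem[Ar]{Ar} M. Artin, \emph{Algebraic approximation of structures over complete local rings}, Publ. Math. IH\'ES 36 (1969).

\bibitem[AR]{AR} M. Auslander, I. Reiten, \emph{$D\mathrm{Tr}$-periodic modules and functors}, CMS Conf. Proc. 18 (1996).

\bibitem[Be]{Be} P. A. Bergh, \emph{On the existence of cluster tilting objects in triangulated categories}, J. Algebra 417 (2014).

\bibitem[Br]{Br} E. Brieskorn, \emph{Singular elements of semi-simple algebraic groups}, Actes du Congr\`es International des Math\'ematiciens (Nice, 1970), vol. 2.

\bibitem[BMRRT]{BMRRT} A. Buan, R. Marsh, M. Reineke, I. Reiten, G. Todorov, \emph{Tilting theory and cluster combinatorics}, Adv. Math. 204 (2006).

\bibitem[BIKR]{BIKR} I. Burban, O. Iyama, B. Keller, I. Reiten, \emph{Cluster tilting for one-dimensional hypersurface singularities}, Adv. Math. 217 (2008), arXiv:0704.1249.

\bibitem[C]{C} M. Christ, \emph{Cluster theory of topological Fukaya categories. Part II: Higher Teichm\"uller theory}, arXiv:2510.05925.

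\bibitem[DH]{DH} H. Dao, C. Huneke, \emph{Vanishing of Ext, cluster tilting modules and finite global dimension of endomorphism rings}, Amer. J. Math. 135 (2013).

\bibitem[DITV]{DITV} H. Dao, O. Iyama, R. Takahashi, C. Vial, \emph{Non-commutative resolutions and Grothendieck groups}, J. Noncommut. Geom. 9 (2015), arXiv:1205.4486.

\bibitem[El]{El} R. Elkik, \emph{Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'Ecole Norm. Sup. 6 (1973).

\bibitem[FG]{FG} V. Fock, A. Goncharov, \emph{Moduli spaces of local systems and higher Teichm\"uller theory}, Publ. Math. IH\'ES 103 (2006).

\bibitem[FL]{FL} R. Friedman, R. Laza, \emph{The higher Du Bois and higher rational properties for isolated singularities}, J. Algebraic Geom. 33 (2024), arXiv:2207.07566.

\bibitem[GLS]{GLS} C. Geiss, B. Leclerc, J. Schr\"oer, \emph{Rigid modules over preprojective algebras}, Invent. Math. 165 (2006).

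\bibitem[I]{I} O. Iyama, \emph{Higher-dimensional Auslander-Reiten theory on maximal orthogonal subcategories}, Adv. Math. 210 (2007).

\bibitem[IW]{IW} O. Iyama, M. Wemyss, \emph{Reduction of triangulated categories and maximal modification algebras for $cA_n$ singularities}, J. Reine Angew. Math. 738 (2018).

\bibitem[Ke]{Ke} B. Keller, \emph{On the cyclic homology of ringed spaces and schemes}, Doc. Math. 3 (1998).

\bibitem[KL]{KL} B. Keller, M. Liu, \emph{A Higgs category for the cluster variety of triples of flags}, arXiv:2509.04863.

\bibitem[Mi]{Mi} J. Miyachi, \emph{Localization of triangulated categories and derived categories}, J. Algebra 141 (1991).

\bibitem[MP]{MP} M. Musta\c{t}\u{a}, M. Popa, \emph{Hodge ideals for $\mathbb Q$-divisors, $V$-filtration, and minimal exponent}, Forum Math. Sigma 8 (2020).

\bibitem[SV]{SV} J. T. Stafford, M. Van den Bergh, \emph{Noncommutative resolutions and rational singularities}, Michigan Math. J. 57 (2008).

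\bibitem[V1]{V1} M. Van den Bergh, \emph{Three-dimensional flops and noncommutative rings}, Duke Math. J. 122 (2004).

\bibitem[V2]{V2} M. Van den Bergh, \emph{Non-commutative crepant resolutions}, in: The legacy of Niels Henrik Abel, Springer, 2004.

\bibitem[We]{We} C. Weibel, \emph{The Hodge filtration and cyclic homology}, $K$-Theory 12 (1997).

\bibitem[Y]{Y} Y. Yoshino, \emph{Cohen-Macaulay modules over Cohen-Macaulay rings}, London Math. Soc. Lecture Note Ser. 146, 1990.

\end{thebibliography}

\end{document}
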